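\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Orb}{Orb}

\begin{document}

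\title{Counting $\SL_2(\F_{2^f})$-extensions of a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q=2^e$ and $q=2^f$. We count, by discriminant, the extensions of $\F_Q(t)$ of degree $q+1$ with Galois group $\SL_2(\F_q)$, assuming that $\gcd(e,f)$ exceeds an absolute constant. The count is given by the product of the local masses up to a power-saving error, and its order of growth is $X^{(f+1)/(2q-2)}$.

The constant field is not required to be large in terms of the group. In particular, the Malle--Bhargava principle holds for infinitely many non-abelian simple groups over a single global field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global field and $G$ a finite transitive permutation group. Malle's conjecture \cite{Mal04} predicts the number of extensions of $K$ with Galois group $G$ and bounded discriminant. The Malle--Bhargava principle \cite{Bha07} goes further: the generating series of these extensions should behave like the product of the generating series of the local ones. When the characteristic of $K$ divides $|G|$, each completion has infinitely many $G$-extensions and Malle's exponent is no longer the right one. Conjectures for this wild case were proposed by Lagemann \cite{Lag12} and by Darda and Yasuda \cite{DY25a}.

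When $G=S_n$ with $n\le5$, the count is known over every global field by Bhargava, Shankar and Wang \cite{BSW15}. When $K=\F_Q(t)$ with $Q$ prime to $|G|$, the topology of Hurwitz spaces gives an upper bound \cite{ETW17}, the order of growth \cite{LL25} and the leading constant \cite{San25}, provided that $Q$ is large in terms of $G$. In the wild case there are results for abelian $p$-groups \cite{Lag12,Lag15,DY25b}, and Gundlach and Seguin \cite{GS25} count certain $p$-extensions of nilpotency class two by their last ramification jump. For the groups $\mathrm{PSL}_2(\F_q)$ over $\mathbb{Q}$, upper bounds are given in \cite{Alb26}. We know of no published asymptotic count by discriminant for an infinite family of non-abelian simple groups over one fixed global field. This paper gives such a count.

Throughout, $Q=2^e$, $q=2^f$, $K=\F_Q(t)$, and $G=\SL_2(\F_q)\cong\PGL_2(\F_q)$ acts on the $q+1$ points of $\mathbb{P}^1(\F_q)$. Let $N(n)$ be the number of isomorphism classes of separable extensions of $K$ of degree $q+1$ whose Galois closure has group $G$ and whose discriminant divisor has degree $n$. For a place $v$, let $\Gamma_v$ be the absolute Galois group of $K_v$. A continuous homomorphism $\rho\colon\Gamma_v\to G$ defines an \'etale algebra of degree $q+1$, and we write $\mathfrak{d}(\rho)$ for its discriminant exponent. Put
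\[
Z_v(T)=\frac1{|G|}\sum_{\rho\colon\Gamma_v\to G}T^{\mathfrak{d}(\rho)\deg v},\qquad
\prod_vZ_v(T)=\sum_{n\ge0}z_nT^n,\qquad d=2(q-1),\qquad\alpha=\frac{f+1}{d}.
\]

\begin{theorem}\label{thmmain}
There is an absolute constant $r_0$ such that the following hold, for some $\eta>0$, whenever $\gcd(e,f)\ge r_0$.
\begin{enumerate}
\item We have $N(n)=z_n/f+O(Q^{(\alpha-\eta)n})$.
\item We have $N(n)=\Theta(n)Q^{\alpha n}+O(Q^{(\alpha-\eta)n})$, where $\Theta(n)\ge0$ depends only on $n$ modulo $d$ and has mean value
\[
\frac{Q}{(Q-1)fd}\prod_v\bigl(1-Q^{-\deg v}\bigr)Z_v(Q^{-\alpha})>0.
\]
\end{enumerate}
\end{theorem}

The factor $f$ is the order of the outer automorphism group of $G$. Fixing $Q$ and letting the group vary gives the following.

\begin{corollary}\label{corfixed}
Fix $Q=2^e$ with $e\ge r_0$. For every power $q=2^f>1$ of $Q$, the number of extensions of $\F_Q(t)$ of degree $q+1$ with group $\SL_2(\F_q)$ and discriminant of norm at most $X$ is $\asymp X^{(f+1)/(2q-2)}$ as $X\to\infty$.
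\end{corollary}

Malle's formula would give the exponent $2/q$, which comes from the involutions. The true exponent is larger by a factor of about $f/4$. It comes from places whose inertia group is a full Sylow $2$-subgroup with ramification break $1$. We also obtain independence of local behaviour.

\begin{corollary}\label{corfrob}
Suppose $\gcd(e,f)\ge r_0$. Let $\Sigma$ be a finite set of places, and choose a conjugacy class $C_v\subset G$ for each $v\in\Sigma$. Order by discriminant the surjections from the absolute Galois group of $K$ onto $G$ that are unramified on $\Sigma$. The proportion with Frobenius in $C_v$ for all $v\in\Sigma$ tends to $\prod_{v\in\Sigma}|C_v|/|G|$.
\end{corollary}

Lang's map \cite{Lan56} describes a $G$-extension by a cycle of $r=\gcd(e,f)$ rank two vector bundles, each a modification of the Frobenius pullback of the previous one. The main term comes from the equidistribution of Hecke correspondences, which we deduce from a spectral gap as in \cite{COU01}. The difficulty is to bound the extensions having much ramification of other kinds. Since $Q$ is fixed, we cannot afford the usual loss of a factor $C^n$ with $C$ depending on $G$.

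We use two estimates instead. The first cuts the cycle at one bundle, and so pays for local conditions in only one of the $r$ factors. It handles all ramification except that with break $1$ and a large inertia $2$-group. For the latter we use a geometric sieve in the manner of Ekedahl \cite{Eke91}. It combines Poonen's substitution by $p$-th powers \cite{Poo03} with a fibration into lattices, an idea used for quadrics by Browning and Heath-Brown \cite{BH21}. Our method does not cover small values of $\gcd(e,f)$, and in particular it says nothing about $\F_2(t)$.

\subsection{Outline}
Section \ref{seclocal} describes the local extensions by reduced Artin--Schreier forms. Section \ref{sectest} converts conditions on them into test functions on $\PGL_2$. Section \ref{secglobal} contains the global estimates and Section \ref{secsieve} the sieve. We prove the results above in Section \ref{secformula}.

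\subsection{Conventions}
We assume that $r=\gcd(e,f)$, and hence $f$, exceeds a sufficiently large absolute constant. Implied constants and $o(\cdot)$ terms may depend on $Q$, $q$ and $\Sigma$, with one exception: \emph{the constant in an $O(\cdot)$ that occurs in an exponent is absolute}. For an $\F_2$-algebra $E$ we put $E'=E\otimes_{\F_2}\F_q$. We let $\sigma$ act on $E'$ by squaring on $E$ and trivially on $\F_q$. Note that every value of $\sigma$ is a square in $E'$.

\section{Exponents and local extensions}\label{seclocal}

\subsection{Orbits of the doubling map}
Let $\kappa\ge1$ be odd, let $J$ be a coset of $\langle2\rangle$ in $(\Z/\kappa)^\times$, and put $h=|J|$. An \emph{exponent} is a number $j/\kappa$ with $j\in\Z$ and $j\bmod\kappa\in J$. It is \emph{odd} if $j$ is odd. For $s\ge0$, let $M(s)$ be the number of odd exponents in $(0,s]$.

\begin{lemma}\label{lemorbit}
Put $s_0=(1+s)/2$.
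\begin{enumerate}
\item $M(s)$ is the sum of the $h$ exponents in $(s_0-1,s_0]$. Hence $M(s)\le hs_0$ and $M(s+2)=M(s)+h$.
\item If $\kappa>1$, then $M(s)\le hs_0-1/3$.
\item If $\kappa>1$ and $s<1$, then either $M(s)\le hs_0-h/20$, or $s>3/5$ and $M(1)\le hs_0-1/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Doubling modulo $1$ permutes the exponents in $(0,1]$. So their sum equals the number of them that exceed $1/2$. This is the assertion for $s=0$. As $s$ grows, both sides increase by one exactly when $s_0$ is an exponent, that is, when $s$ is an odd exponent.

(2) Here $h\ge2$. Two exponents at maximal distance in $\mathbb{R}/\Z$ are at distance at least $1/3$, since otherwise doubling would increase their distance. Now use $hs_0-M(s)=\sum(s_0-\xi)$, where $\xi$ runs over the exponents in $(s_0-1,s_0]$.

(3) Each exponent counted by $M(s)$ contributes at least $(1-s)/2$ to the last sum. If $s\le3/5$, the sum is therefore at least $\max(M(s)/5,\,h/2-M(s))\ge h/12$. If $s>3/5$ and $M(s)\le3h/4$, it is at least $h/20$. In the remaining case, $h-M(1)=\sum_{\xi\in(0,1]}(1-\xi)$ is a positive integer which is at least $\frac34h(1-s)$. It is thus at least $\frac12h(1-s)+\frac13$.
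\end{proof}

\subsection{Reduced forms}\label{secreduced}
Fix a place $v$. Write $K_v=k_v((\varpi))$, $\cO=k_v[[\varpi]]$ and $R=|k_v|=Q^{\deg v}$. Let $\rho\colon\Gamma_v\to G$ be wildly ramified. Its image has a non-trivial normal $2$-subgroup, so it fixes a unique point of $\mathbb{P}^1(\F_q)$. After conjugation in $\PGL_2(\F_q)$ we have $\rho=\mat{1}{\zeta}{0}{\chi}$.

The character $\chi$ cuts out a tame cyclic extension $L=k_L((\pi))$ of odd ramification index $\kappa$, where $\pi^\kappa\in k_L^\times\varpi$. By Hilbert's Theorem 90, the eigenspace
\[
L_\chi=\{z\in L':\tau(z)=\chi(\tau)z\text{ for all }\tau\in\Gamma_v\}
\]
is free of rank one over $K_v'$. It consists of the Laurent series $\sum z_{(j)}\pi^{-j}$ with $z_{(j)}$ in certain $k_v$-subspaces $B_j\subset k_L'$. If $V\subset\F_q$ is an additive subgroup stable under $\chi$, then the inertia group acts on $k_L\otimes V$ through the conjugates $\chi^{2^i}$, all with the same multiplicity. Galois descent therefore gives a coset $J$ as above such that
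\begin{equation}\label{eqdim}
\dim_{k_v}\bigl(B_j\cap(k_L\otimes V)\bigr)=
\begin{cases}\dim_{\F_{2^h}}V&\text{if }j/\kappa\text{ is an exponent},\\0&\text{otherwise.}\end{cases}
\end{equation}
The map $\sigma$ is a bijection from $B_j\pi^{-j}$ to $B_{2j}\pi^{-2j}$.

By the additive Theorem 90 there is $y\in(K_v^{\mathrm{sep}})'$ with $\tau(y)=\chi(\tau)y+\zeta(\tau)$ for all $\tau$. Then $z=y-\sigma(y)$ lies in $L_\chi$. Changing $y$ by an element of $L_\chi$, we may assume that $z$ is \emph{reduced}: its polar part involves only odd exponents. The character $\chi$ and this polar part determine $\rho$ up to $q$ choices. Apply the formula for the break of an Artin--Schreier extension to the images of $z$ under the linear forms $\F_q\to\F_2$. For $j>0$, it shows that the upper ramification group $V_j=\zeta(\Gamma_v^{j/\kappa})$ is the smallest subgroup $V$ with $z_{(i)}\in k_L\otimes V$ for all $i\ge j$.

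We call $(\chi,(V_j)_j)$ the \emph{type} of $\rho$. For $1\le l\le f/h$, let $s_l$ be the largest $j/\kappa$ with $\dim_{\F_{2^h}}V_j\ge l$, or $0$ if there is none. Thus $s=s_1$ is the last break. By \eqref{eqdim}, for a given type and $s'\ge0$, the terms of $z$ with exponent greater than $s'$ can be chosen in at most
\begin{equation}\label{eqchoices}
R^{\sum_l\max(M(s_l)-M(s'),\,0)}
\end{equation}
ways. For inertia groups $\Z/p\rtimes\mu_m$, such a count of coefficients appears in \cite{Pri02}.

\subsection{The discriminant}
The \emph{weight} of $\rho$ is $\delta=\mathfrak{d}(\rho)/d$. For wild $\rho$ it depends only on the type. Put $\rk(u)=h\cdot\#\{l:s_l>0,\ 1+s_l\ge u\}$. The discriminant exponent is the Artin conductor of the permutation representation \cite[Ch.~VI]{Ser79}, and a group $V$ of translations has $q/|V|$ orbits on $\F_q$. Hence $\mathfrak{d}(\rho)\ge\int_0^{1+s}q(1-2^{-\rk(u)})\,du$, with equality if $\kappa=1$. In particular
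\begin{equation}\label{eqweight}
\delta\ge\frac12\int_0^{1+s}\bigl(1-2^{-\rk(u)}\bigr)\,du\ge\frac{1+s}4.
\end{equation}
There are at most $|G|^2$ tame homomorphisms. For these we put $s=0$, and we regard each conjugacy class as a type. A ramified one has $\delta\ge1/3$, since an element of odd order at least $3$ has index at least $2(q-1)/3$. Altogether there are $\ll\delta^f$ ramified types of weight $\delta$.

\begin{definition}
A wild $\rho$ is \emph{simple} if $\kappa=1$, $s=1$ and $|V_1|>2^{f/2}$. It is \emph{basic} if moreover $V_1=\F_q$. A ramified $\rho$ that is not simple is \emph{exceptional}.
\end{definition}

A basic $\rho$ has weight $1$, and a simple one has weight in $[1-2^{-f/2},1]$. The \emph{mass} of a set of homomorphisms is its cardinality divided by $|G|$. The unramified homomorphisms have mass $1$.

\begin{lemma}\label{lemmass}
The basic homomorphisms have mass $R^f+O(R^{f-1})$. The other simple ones have mass $O(R^{f-1})$.
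\end{lemma}

\begin{proof}
There are $q+1$ choices for the fixed point and $q-1$ unramified characters $\chi$. Each of the $R^f$ coefficients $z_{(1)}\in B_1$ arises from $q$ cocycles $\zeta$. For each proper subgroup $V\subset\F_q$, the intersection $B_1\cap(k_L\otimes V)$ is a proper subspace of $B_1$.
\end{proof}

\section{Twisted conjugacy and test functions}\label{sectest}

\subsection{Lang's correspondence}
Write $\bG(E)=\PGL_2(E')$. This group acts on itself by \emph{twisted conjugation}, $\gamma\mapsto x^{-1}\gamma\sigma(x)$. Let $E$ be a field. By Lang's theorem \cite{Lan56}, each $\gamma\in\bG(E)$ equals $g\sigma(g)^{-1}$ for some $g\in\bG(E^{\mathrm{sep}})$. Then $\rho_\gamma(\tau)=g^{-1}\tau(g)$ is a homomorphism to $G$. Every homomorphism arises in this way, by Theorem 90 for $\SL_2$.

So twisted conjugacy classes correspond bijectively to conjugacy classes of homomorphisms, and the stabilizer of $\gamma$ is isomorphic to the centralizer $C(\rho_\gamma)$ (see \cite[\S2.2]{GS25}). The fixed points of $\rho_\gamma$ on $\mathbb{P}^1(\F_q)$ correspond to the \emph{stable lines} of $\gamma$, that is, the free rank one summands of $E'^2$ preserved by $\gamma\sigma$. We call $\gamma$ \emph{irreducible} if it has no stable line.

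\subsection{Orbital integrals}
Let $U_v=U_v(0)=\bG(\cO)$, and let $U_v(j)$ be the congruence subgroup modulo $\varpi^j$. Normalize the Haar measure by $\vol U_v=1$. An element of $\bG(K_v)$ is represented by an integral matrix that is primitive at each place $w$ of $K'$ above $v$. Its \emph{size} at $w$ is the valuation of the determinant of this matrix. A bound on the size refers to all $w\mid v$. For a locally constant, compactly supported function $\phi$, put
\[
\Orb(\rho_\gamma,\phi)=\int_{\bG(K_v)}\phi(x^{-1}\gamma\sigma(x))\,dx.
\]

\begin{lemma}\label{lemorbital}
\begin{enumerate}
\item A homomorphism with last break $s$ is $\rho_\gamma$ for some $\gamma$ of size at most $2(1+s)$.
\item If $\gamma$ has size less than $j$, then $x\mapsto x^{-1}\gamma\sigma(x)$ is a measure-preserving bijection from $U_v(j)$ to $U_v(j)\gamma$.
\item We have $\int\phi=|G|^{-1}\sum_\rho\Orb(\rho,\phi)$.
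\item $\Orb(\rho,\one_{U_v})$ is $1$ if $\rho$ is unramified, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be the fixed field of $\ker\rho$. Its different $\mathfrak{D}$ has valuation at most $1+s$, where $\varpi$ has valuation $1$. View $\rho$ as taking values in $\SL_2(\F_q)$. Let the rows of $g$ be an $\cO'$-basis of $\{z\in\cO_F'^2:\tau(z)=z\rho(\tau)\}$. This module is stable under $\sigma$, so $\gamma=g\sigma(g)^{-1}$ has integral inverse. The image of $\cO_F\otimes_\cO\cO_F$ in $\prod_\tau\cO_F$ contains $\prod_\tau\mathfrak{D}$, so $\mathfrak{D}g^{-1}$ is integral. Hence so is $\mathfrak{D}^2\gamma$.

(2) The endomorphism $\iota(x)=\gamma\sigma(x)\gamma^{-1}$ maps $U_v(i)$ into $U_v(i+1)$ for all $i\ge j$. So $x^{-1}\iota(x)=u$ has the unique solution $x^{-1}=u\,\iota(u)\,\iota^2(u)\cdots$. The same holds in each quotient $U_v(j)/U_v(i)$.

(3) In the situation of (2), the function
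\begin{equation}\label{eqexact}
\phi_\rho=\frac{\one_{U_v(j)\gamma}}{|C(\rho)|\vol U_v(j)},\qquad\rho=\rho_\gamma,
\end{equation}
has orbital integral $1$ on the class of $\rho$ and $0$ on all other classes. The formula holds for these functions, and they span.

(4) The orbital integral is a non-negative integer. It is positive for unramified $\rho$ by the proof of (1). Now apply (3).
\end{proof}

The following matrices are better adapted to wild ramification.

\begin{lemma}\label{lemlattice}
Fix a wild type, and put $\tilde s=\max(s,1)$. There is $\theta\in\cO'$, with $\dim_{k_v}\cO'/\theta=(f/h)M(\tilde s)$, such that each $\rho$ of this type is given by a matrix
\[
\gamma_\beta=\begin{pmatrix}1&\beta\\0&\theta\end{pmatrix},\qquad\beta=\beta(\rho)\in\cO'.
\]
If $i\ge1$ is an integer and $s'=s-2i\ge1$, then $\varpi^i\mid\theta$, and the number of values of $\beta(\rho)$ modulo $\varpi^{2i}$ is bounded by \eqref{eqchoices}. Moreover, $\gamma_\beta$ has size at most $2(1+s)$.
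\end{lemma}

\begin{proof}
Put $s_0=(1+\tilde s)/2$. Let $\Lambda=\cO'\lambda\subset L_\chi$ be the lattice of series whose exponents are at most $s_0$. The lattice $\Lambda^+=\cO'\sigma(\lambda)$ allows the exponents $2\xi-k$, where $\xi\le s_0$ is an exponent and $k\ge0$ is an integer. These are the even exponents up to $\tilde s+1$ and the odd exponents up to $\tilde s$. As $s_0\le\tilde s$, the lattice $\Lambda^+$ contains both $\Lambda$ and the reduced form $z$.

Take $g=\mat{1}{y}{0}{\lambda}$. Then $g\sigma(g)^{-1}=\gamma_\beta$ with $\theta=\lambda/\sigma(\lambda)$ and $\beta=z/\sigma(\lambda)$. The dimension of $\Lambda^+/\Lambda$ is $f/h$ times the sum of $2\xi-\xi$ over the exponents $\xi\in(s_0-1,s_0]$. This is $(f/h)M(\tilde s)$ by Lemma \ref{lemorbit}. The lattices attached in the same way to $s'$ are $\varpi^i\Lambda\subset\varpi^{2i}\Lambda^+$, which gives the second assertion. Finally, $\varpi^{\lceil s_0\rceil}\Lambda^+\subset\Lambda$.
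\end{proof}

\subsection{Basic ramification}
Let $\Omega_v$ be the double coset of elements of size exactly $1$ at every $w\mid v$. Its volume is $\prod_{w\mid v}(|k_w|+1)=R^f+O(R^{f-1})$. An element of $\Omega_v$, represented by a primitive matrix $A$, is \emph{good} if its homomorphism is basic and $A\sigma$ sends a generator of the stable line in $\cO'^2$ to a generator. Otherwise it is \emph{bad}. The sets $\Omega_v^\good$ and $\Omega_v^\bad$ are stable under twisted conjugation by $U_v$. By Lemma \ref{lemorbital}(2), they are bi-invariant under $U_v(3)$.

\begin{proposition}\label{propgood}
$\Orb(\rho,\one_{\Omega_v^\good})$ is $1$ if $\rho$ is basic, and $0$ otherwise. If $\rho$ is simple but not basic, then $\Orb(\rho,\one_{\Omega_v^\bad})\ge1$. Moreover, $\vol\Omega_v^\bad\ll R^{f-1}$.
\end{proposition}

\begin{proof}
For simple $\rho$, the matrix $\gamma_\beta$ of Lemma \ref{lemlattice} has $\theta\in\varpi\cO'^\times$. So it lies in $\Omega_v$, and it is good exactly when $\rho$ is basic. Suppose this is so. Every coset $xU_v$ contains some $x=\mat{1}{a}{0}{b}$, and
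\[
x^{-1}\gamma_\beta\sigma(x)=\begin{pmatrix}1&\sigma(a)+\beta\sigma(b)-a\theta'\\0&\theta'\end{pmatrix},\qquad\theta'=\theta\sigma(b)/b.
\]
If this element is good, the matrix is integral and $\sigma(b)/b$ is a unit. Since $\sigma$ permutes the places $w$ and doubles valuations, $b$ is a unit. Looking at the deepest pole of $a$, we then find that $a$ is integral. Thus $x\in U_v$, and the orbital integral is $1$. The last assertion follows from Lemmas \ref{lemmass} and \ref{lemorbital}(3).
\end{proof}

\subsection{Exceptional ramification}
We say that $\phi$ has \emph{level} $j$ if it is left-invariant under $U_v(j)$. In Proposition \ref{propcut}, level $j$ will cost a factor $R^{3fj/r}$. The next result shows that every exceptional type can pay this cost.

\begin{proposition}\label{propmajorant}
For each exceptional type of weight $\delta$ there is a function $\phi\ge0$ of some level $j$, supported in size at most $8\delta$, such that $\Orb(\rho,\phi)\ge1$ for all $\rho$ of this type and
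\begin{equation}\label{eqmajorant}
R^{3fj/r}\int\phi\ll R^{(f+1-1/20)\delta-1}.
\end{equation}
\end{proposition}

\begin{proof}
We have three constructions. Each is supported in size at most $2(1+s)\le8\delta$, and each has $\int\phi\ll R^\mu$ with $\mu$ as indicated.

(A) Sum the functions \eqref{eqexact} over the classes of the type. Then $j\le2s+3$. By \eqref{eqchoices}, $\mu=\sum_lM(s_l)$ in the wild case, while $\mu=0$ in the tame case.

(B) Take the indicator function of $U_v\gamma_0U_v$, with $\gamma_\beta$ as in Lemma \ref{lemlattice}. Then $j=0$ and $\mu=(f/h)M(\tilde s)$.

(C) Suppose $i\ge1$ and $s'=s-2i\ge1$, and put $j=2i$. The set $U_v(j)\gamma_\beta U_v(j)$ depends only on $\beta$ modulo $\varpi^j$, and its volume is $R^{(f/h)M(s)}\vol U_v(j)$. Twisted conjugation by $\mat{1}{a}{0}{1}$ changes $\beta$ by $\sigma(a)-a\theta$, which is divisible by $\varpi^j$ when $a\in\varpi^i\cO'$. So the indicator function of this set has orbital integral at least $R^{fi}\vol U_v(j)$ at $\gamma_\beta$. Divide by this number, and sum over the values of $\beta(\rho)$ modulo $\varpi^j$. Since $(f/h)M(s)-fi=(f/h)M(s')$, we obtain $\mu=\sum_{l=1}^{f/h}M(\max(s_l,s'))$.

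We must achieve $\mu+3fj/r+1\le(f+0.95)\delta$. For a tame type, (A) does this because $\delta\ge1/3$. For a wild type, let $T$ be the length of the interval $\{u\in(0,1+s]:\rk(u)\le f/2\}$. On this interval $f(1-2^{-\rk(u)})\ge\rk(u)+f/2-1$, by concavity. We also note that $f2^{-f/2}(1+s)/2\le\delta/100$, by \eqref{eqweight}.

\emph{Case 1: $T\ge1/10$.} Put $i=\lceil T/2\rceil$. Use (C) if $s-2i\ge1$. Otherwise $s<T+3$, and we use (A). Either way $j\le2T+9\le100T$. By Lemma \ref{lemorbit}(1) and \eqref{eqweight},
\[
\mu\le\frac f2(1+s-T)+\frac12\int_{1+s-T}^{1+s}\rk(u)\,du\le(f+0.01)\delta-\frac{fT}5.
\]
This suffices, since $300fT/r+1\le fT/5$ for large $r$.

\emph{Case 2: $T<1/10$ and $\kappa=1$.} The breaks are odd integers, so $T=0$. As the type is not simple, $s\ge3$. By \eqref{eqweight} we have $\delta\ge1.99$, and (B) gives $\mu=f(1+s)/2\le(f+0.01)\delta$. This suffices.

\emph{Case 3: $T<1/10$ and $\kappa>1$.} Here $\rk(u)\ge h\ge2$ on $(0,1+s]$. As $T2^{-h}/2\le1/(40h)$, we get from \eqref{eqweight}
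\[
\delta\ge(1-2^{-f/2})\frac{1+s}2-\frac1{40h},\qquad\text{hence}\qquad f\,\frac{1+s}2\le(f+0.01)\delta+\frac f{40h}.
\]
Suppose $s<1$ and the first alternative of Lemma \ref{lemorbit}(3) holds. Then (A) gives $j\le5$ and $\mu\le(f+0.01)\delta+f/80-f/20$, which suffices. In all other cases, Lemma \ref{lemorbit} gives $s>3/5$ and $M(\tilde s)\le h(1+s)/2-1/3$. Then $\delta\ge0.78$, and (B) gives
\[
\mu+1\le(f+0.01)\delta-\frac fh\Bigl(\frac13-\frac1{40}\Bigr)+1\le(f+0.01)\delta+0.7\le(f+0.91)\delta.\qedhere
\]
\end{proof}

\begin{corollary}\label{cormass}
The ramified non-basic homomorphisms $\Gamma_v\to G$ of weight $\delta$ have mass $\ll\delta^fR^{(f+1-1/20)\delta-1}$.
\end{corollary}

\begin{proof}
For exceptional types, use Proposition \ref{propmajorant} and Lemma \ref{lemorbital}(3). For simple ones, use Lemma \ref{lemmass} and $\delta\ge1-2^{-f/2}$.
\end{proof}

\section{Cycles of vector bundles}\label{secglobal}

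\subsection{The counting integral}
Put $Q'=Q^{f/r}$. Then $K'=\prod_{i\in\Z/r}K_i$, where $K_i\cong\F_{Q'}(t)$ and $\sigma(K_{i-1})\subset K_i$. Let $\mathbb{A}$ be the ring of adeles of $K$, and put $U=\prod_vU_v$. The space $\mathcal{X}=\bG(K)\backslash\bG(\mathbb{A})$ is the product of the spaces $\mathcal{X}_i=\PGL_2(K_i)\backslash\PGL_2(\mathbb{A}_{K_i})$. We consider parts of the integral
\begin{equation}\label{eqintegral}
\int_{\mathcal{X}}\sum_{\gamma\in\bG(K)}\phi(x^{-1}\gamma\sigma(x))\,dx.
\end{equation}
Test functions $\phi$ are non-negative, and their factor at any place not mentioned is $\one_{U_v}$. Let $I(\phi)$ be the contribution of those $\gamma$ for which $\rho_\gamma$ is surjective. For $\phi=\bigotimes\phi_v$, unfolding gives
\begin{equation}\label{equnfold}
I(\phi)=\frac1{|G|}\sum_{\rho\text{ surjective}}\ \prod_v\Orb(\rho|_{\Gamma_v},\phi_v).
\end{equation}

A point of $\mathcal{X}/U$ is a tuple of rank two bundles $E_i$ on $\mathbb{P}^1_{\F_{Q'}}$, each taken up to twist. So $E_i=\mathcal{O}\oplus\mathcal{O}(-k_i)$ with $k_i\ge0$. The corresponding subset of $\mathcal{X}$ has volume $\asymp\prod_iQ'^{-k_i}$. Put $k(x)=\max_ik_i$, and note that $\sigma(x)$ has invariants $2k_{i-1}$.

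Given $x$ and $\gamma$, the sizes of $x^{-1}\gamma\sigma(x)$ at the places of $K_i$ form an effective divisor, say of degree $n_i$. The component $\gamma_i$ is a map from $\sigma^*E_{i-1}$ to a twist of $E_i$, defined up to a constant, whose determinant has this divisor. It is given by a matrix $A_i$ of binary forms of degrees
\begin{equation}\label{eqdegrees}
\frac12\begin{pmatrix}n_i+k_i-2k_{i-1}&n_i+k_i+2k_{i-1}\\n_i-k_i-2k_{i-1}&n_i-k_i+2k_{i-1}\end{pmatrix}.
\end{equation}
The first column is non-zero, so $2k_{i-1}\le n_i+k_i$. Therefore
\begin{equation}\label{eqheight}
k(x)\le\max_in_i.
\end{equation}

We will use that a non-zero polynomial of degree at most $n$ has $o(n)$ distinct prime factors and $Q^{o(n)}$ divisors. Consider $2\times2$ matrices over $\F_{Q'}[t]$ whose entries satisfy given non-negative degree bounds, adding up to $n$ on each diagonal. Then
\begin{equation}\label{eqdivisor}
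\#\{\text{such matrices with a given non-zero determinant}\}\ll Q'^{\,n+o(n)}.
\end{equation}
Indeed, choose one diagonal and factor the product of the other. If that product is zero, reverse the roles of the diagonals.

\subsection{Cutting the cycle}

\begin{proposition}\label{propcut}
Let $\phi=\bigotimes\phi_v$, where $\phi_v$ has level $j_v$ and is supported in size at most $\ell_v$. Then
\[
I(\phi)\ll\Bigl(1+\sum_v\ell_v\deg v\Bigr)\,Q^{(3f/r)\sum_vj_v\deg v}\int\phi.
\]
\end{proposition}

\begin{proof}
Let $W_0$ be the component of $\prod_vU_v(j_v)$ in $\PGL_2(\mathbb{A}_{K_0})$. By linearity, we may assume that $\phi$ is a product $\prod_i\phi_i$ over the $r$ factors, with $\phi_0$ left-invariant under $W_0$. Put $\mathcal{K}_i(x,y)=\sum_\gamma\phi_i(x^{-1}\gamma y)$, so that $\int_{\mathcal{X}_i}\mathcal{K}_i(x,y)\,dx=\int\phi_i$ for every $y$. The integrand of \eqref{eqintegral} is $\prod_i\mathcal{K}_i(x_i,\sigma(x_{i-1}))$.

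The function $\mathcal{K}_0(\cdot,y)$ is constant on $x_0W_0$, so $\mathcal{K}_0(x_0,y)\le\vol(x_0W_0)^{-1}\int\phi_0$. Insert this bound, and integrate over $x_{r-1},\dots,x_1$ in this order. We are left with $\int\phi$ times the number of $W_0$-orbits in $\mathcal{X}_0$ allowed by \eqref{eqheight}. For each value of $k_0$ there are at most $Q'^{\,3\sum j_v\deg v}$ such orbits.
\end{proof}

\subsection{The cusp}
Let $S$ be a finite set of places. We say that $\phi_S=\bigotimes_{v\in S}\phi_v$ has \emph{complexity} $c=\sum_{v\in S}\ell_v\deg v$ if each $\phi_v$ is bi-invariant under $U_v(\ell_v)$, supported in size at most $\ell_v$, and bounded by $Q^{3f\ell_v\deg v}$. Then $\int\phi_S\le Q^{O(fc)}$.

From now on, $D$ denotes a reduced effective divisor of $K$ of degree $m$ that is disjoint from $S$. Put $\Omega_D=\prod_{v\mid D}\Omega_v$, and define $\Omega_D^\good$ and $\Omega_D^\bad$ similarly. Note that $\vol\Omega_D\ll Q^{fm+o(m)}$. Let $I_H(\phi)$ be the contribution to \eqref{eqintegral} of all pairs $(x,\gamma)$ with $k(x)\le H$. Let $I^*(\phi)$ be the contribution of the pairs for which $\gamma$ is irreducible or $k(x)\le m/4$. Thus $I^*\ge I$, and $I^*\ge I_H$ for $H\le m/4$.

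\begin{proposition}\label{propcusp}
Let $\phi=\phi_S\otimes\one_{\Omega_D}$, with $c\le m$. For $0\le H\le m/4$,
\[
I^*(\phi)-I_H(\phi)\ll Q^{fm-H+O(fc)+o(m)}.
\]
\end{proposition}

\begin{proof}
There are $Q^{O(fc)}$ choices for the divisors of the determinants $\det A_i$, and $m\le n_i\le m+c$. By \eqref{eqheight}, there are $Q^{o(m)}$ choices for the $k_i$. We fix these data, and also the set of $i$ for which $A_i$ is upper triangular.

Multiply the number of choices for $A_i$ by the volume factor $Q'^{-k_i}$. The result is $\ll Q'^{\,n_i-\lambda_i+o(m)}$, with $\lambda_i\ge0$ as follows. If $A_i$ is not upper triangular, all the degrees \eqref{eqdegrees} are non-negative, and \eqref{eqdivisor} gives $\lambda_i=k_i$. If it is upper triangular, its diagonal entries divide the determinant and only the upper right entry is free. This gives $\lambda_i=(n_i+k_i)/2-k_{i-1}$.

It remains to show that $\sum\lambda_i\ge H$ when $k(x)>H$. This is clear if no $A_i$ is upper triangular. If $A_i$ is upper triangular and $A_{i-1}$ is not, then $\lambda_{i-1}+\lambda_i\ge m/2$. If all are upper triangular, then $\gamma$ is reducible. In that case $k(x)\le m/4$, so $\lambda_i\ge m/4$.
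\end{proof}

\begin{lemma}\label{lemsurjective}
Suppose $0\le H<m-c$. Then every $\gamma$ contributing to $I_H(\phi_S\otimes\one_{\Omega_D^\good})$ has $\rho_\gamma$ surjective.
\end{lemma}

\begin{proof}
A stable line would give line subbundles $L_i\subset E_i$, with $k_i'=2\deg L_i-\deg E_i\le H$. Let $o_i$ be the number of zeros of $A_i$ on $\sigma^*L_{i-1}$. Then $k_i'=2k_{i-1}'+2o_i-n_i$. By the definition of a good element there are no zeros above $D$, so $o_i\le n_i-m\le c$. Hence $\sum k_i'=\sum(n_i-2o_i)\ge r(m-c)$, which is a contradiction.

So the image of $\rho_\gamma$ fixes no point of $\mathbb{P}^1(\F_q)$. It contains a Sylow $2$-subgroup, hence two different ones, and these generate $G$.
\end{proof}

\subsection{Equidistribution}
We use the following consequence of the spectral decomposition \cite{MW95} and of Drinfeld's proof of the Ramanujan conjecture \cite{Dri88}. For a global function field $F$, consider the orthogonal complement of the characters in $L^2(\PGL_2(F)\backslash\PGL_2(\mathbb{A}_F))$. On this space, the Hecke operator of degree $|k_w|+1$ at a place $w$ has norm at most $2|k_w|^{1/2}$. The characters in question are the quadratic idele class characters composed with the determinant.

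\begin{proposition}\label{propequi}
Let $\phi=\phi_S\otimes\one_{\Omega_D}$. For $H\ge0$,
\[
I_H(\phi)-\int\phi\ll Q^{fm+O(fc)+o(m)}\bigl(Q^{2fH-m/2}+Q^{-H}\bigr).
\]
\end{proposition}

\begin{proof}
The function $\phi$ is bi-invariant under a normal subgroup $W\subset U$ of index at most $Q^{3fc}$. It acts on $L^2(\mathcal{X})$ with kernel $\mathcal{K}(x,y)=\sum_\gamma\phi(x^{-1}\gamma y)$. Write $\mathcal{K}=\mathcal{K}'+\mathcal{K}''$, where
\[
\mathcal{K}'(x,y)=\frac1{\vol\mathcal{X}}\sum_\omega\Bigl(\int\phi\,\omega\Bigr)\omega(x)\omega(y).
\]
Here $\omega$ runs over the $\ll Q^{3fc}$ characters of $\mathcal{X}$ that are trivial on $W$.

The complement of the characters is an orthogonal sum of invariant subspaces, each orthogonal to the characters in at least one factor $\mathcal{X}_i$. So the operator with kernel $\mathcal{K}''$ has norm $\ll Q^{-m/2+o(m)}\int\phi$. Pairing it with the indicator functions of $xW$ and $yW$ gives
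\[
\mathcal{K}''(x,y)\ll Q^{-m/2+o(m)}\bigl(\vol(xW)\vol(yW)\bigr)^{-1/2}\int\phi.
\]
If $k(x)\le H$ and $y=\sigma(x)$, the middle factor is $\ll Q^{3fc+2fH}$.

Next, $\omega(\sigma(x))=1$, because the determinant of $\sigma(x)$ is a square. By orthogonality, the integral of $\mathcal{K}'(x,\sigma(x))$ over $\mathcal{X}$ is therefore $\int\phi$. The region $k(x)>H$ has volume $\ll Q^{-H}$, so it contributes $\ll Q^{3fc-H}\int\phi$ to this integral.
\end{proof}

\section{The sieve for basic ramification}\label{secsieve}

\subsection{Bad places of large degree}
By a \emph{jet} over a field $E$ of characteristic two we mean a scalar, vector or matrix over $(E[\varpi]/\varpi^4)'$. Matrix jets form an affine space over $\F_2$. Let $\mathcal{M}$ be the subvariety on which the determinant is $\varpi$ times a unit. It is a single orbit under left and right multiplication, so it is geometrically irreducible. We call $A$ \emph{equivalent} to $ux^{-1}A\sigma(x)$, for any unit $u$ and invertible $x$.

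\begin{lemma}\label{lemjets}
There is a proper closed subvariety $\mathcal{Z}\subset\mathcal{M}$, defined over $\F_2$ and stable under equivalence, that contains the jet of every primitive matrix representing an element of $\Omega_v^\bad$, for every $v$.
\end{lemma}

\begin{proof}
Let $k=\overline{\F}_2$. Consider the matrices $\mat{1}{z\varpi}{0}{\varpi}$, where $z\in k'$ lies in $k\otimes V$ for no proper subgroup $V\subset\F_q$. The set $\mathcal{G}\subset\mathcal{M}(k)$ of jets equivalent to one of these is Galois-stable, and it is constructible by Chevalley's theorem.

Goodness can be tested over $k((\varpi))$, where the arguments of Section \ref{sectest} on twisted conjugacy still apply. By the proofs of Lemma \ref{lemlattice} and Proposition \ref{propgood}, an element is good exactly when it is a twisted conjugate of one of the matrices above under $\bG(k[[\varpi]])$. By the proof of Lemma \ref{lemorbital}(2), this happens exactly when its jet lies in $\mathcal{G}$. Proposition \ref{propgood} now shows that $\mathcal{G}$ contains a proportion $1-O(1/R)$ of $\mathcal{M}(k_v)$ for every $v$. So $\mathcal{G}$ is dense, by the Lang--Weil estimate. Let $\mathcal{Z}$ be the closure of its complement.
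\end{proof}

\begin{proposition}\label{proplarge}
Let $\ell$ and $L$ be integers with $1\le L\le\ell/(8f)$, and let $\Delta\in\F_Q[t]'$ be a non-zero-divisor. Consider the matrices $A\in M_2(\F_Q[t]')$ with entries of degree at most $\ell$ and with $\det A=F\Delta$ for some non-zero $F\in\F_Q[t]$. The number of them that represent an element of $\Omega_P^\bad$, for some prime $P\mid F$ with $\deg P\ge L$ at which $A$ is primitive, is
\[
\ll Q^{2(f+1)\ell-L/4+o(\ell)},
\]
uniformly in $\Delta$.
\end{proposition}

\begin{proof}
Let $x$ and $y$ be the columns of $A$. By \eqref{eqdivisor}, the total number of matrices is $\ll Q^{2(f+1)\ell+o(\ell)}$. We discard three sets of first columns, and then sieve in $y$.

\emph{Step 1.} Write each component $x_i$ as a polynomial times a primitive vector of degree $\ell_i$. The polynomial divides $F\Delta_i$. So by \eqref{eqdivisor}, there are $\ll Q^{2(f+1)\ell-L+o(\ell)}$ matrices with $Q'^{\,\ell-\ell_i}\ge Q^L$ for some $i$. We discard them. For each remaining $x$, there are $\ll Q^{fL}$ vectors $y$ of degree at most $\ell$ with $x\wedge y=0$. Moreover, $x$ vanishes modulo no prime lying above a prime of degree at least $L$.

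\emph{Step 2.} The column $y$ lies in the $\F_Q[t]$-lattice
\[
Y_x=\{y\in(\F_Q[t]')^2:x\wedge y\in\Delta\,\F_Q[t]\},
\]
which has rank $f+1$. Choose a reduced basis $e_0,\dots,e_f$, so that $\deg\sum y_je_j=\max(\deg y_j+\deg e_j)$. Let $N_x(k)$ be the number of elements of $Y_x$ of degree at most $k$. If some $\deg e_j>\ell-L$, then $N_x(\ell)\le Q^{(2f+1)L}N_x(\ell-2L)$. Treating $x\wedge y\ne0$ by \eqref{eqdivisor} and $x\wedge y=0$ by Step 1, we find
\[
\sum_xN_x(\ell-2L)\ll Q^{(f+1)(2\ell-2L)+o(\ell)}+Q^{2f\ell+fL}.
\]
So these $x$ account for $\ll Q^{2(f+1)\ell-L+o(\ell)}$ matrices, and we discard them too.

\emph{Step 3.} For a polynomial $a(t)$, let $\hat a$ be the jet $a(t+\varpi)$ over $\overline K$. If $a\in\F_Q[t]$ is written as $\sum_{k=0}^3t^ka_k^4$, then $\hat a=\sum_k(t+\varpi)^ka_k^4$. As the $a_k$ range over $\overline K$, this expression takes every value in $\overline K[\varpi]/\varpi^4$.

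Since $\sigma$ takes square values, equivalence can multiply the determinant by any unit. So the jets in $\mathcal{M}(\overline K)$ with determinant in $\hat\Delta\,\overline K[\varpi]$ meet every equivalence class. They form an irreducible variety, which is therefore not contained in $\mathcal{Z}$. From a fixed finite set of equations for $\mathcal{Z}$, choose one, say $\Psi$, that does not vanish on it.

Where the first entry $x_{(1)}$ of a vector jet $x$ is a unit, the solutions of $x\wedge y\in\varpi\hat\Delta\,\overline K[\varpi]$ are
\[
y=\lambda x+(0,\mu\hat\Delta/x_{(1)}),\qquad\lambda\text{ any scalar jet},\quad\mu\in\varpi\overline K[\varpi].
\]
Substitute this in $\Psi$ and clear denominators. We obtain a non-zero polynomial $\Psi_0$, of degree bounded in terms of $q$, such that $\Psi(x,\cdot)$ does not vanish on all these solutions when $\Psi_0(x)\ne0$. By the Schwartz--Zippel lemma in the variables $a_k$, the polynomial columns with $\Psi_0(\hat x)=0$ form a proportion $\ll Q^{-\ell/4}$. Each has $N_x(\ell)\ll Q^{2\ell+fL}$ by Step 1. As $fL\le\ell/8$, we may discard them.

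\emph{Step 4.} Fix a remaining $x$, and write $y=\sum_{j,k}t^kz_{jk}^4e_j$. The tuple $z=(z_{jk})$ ranges over a box in $\F_Q[t]^{4(f+1)}$ whose sides have $\gg Q^{L/4}$ elements. Both $F(z)=(x\wedge y)/\Delta$ and $\Psi(z)=\Psi(\hat x,\hat y)$ are polynomials in $z$ of bounded degree, with coefficients in $\F_Q[t]$ of degree $\ll\ell$. By Lemma \ref{lemjets}, a prime $P$ as in the statement divides both values.

We have $F(z)=\sum F_jt^kz_{jk}^4$, where $F_j=(x\wedge e_j)/\Delta$. By Step 1, no prime $P$ of degree at least $L$ divides all the $F_j$. Hence any given such prime divides $F(z)$ on a proportion $\ll Q^{-L/4}$ of the box. Say $F_0\ne0$. The $\ll\ell$ primes dividing $F_0$ are then accounted for.

Over $\overline K$, the polynomial $F$ is the fourth power of a linear form. By Step 3, $\Psi$ does not vanish on its zero set. So the resultant of $F$ and $\Psi$ with respect to $z_{00}$ is a non-zero polynomial in the other variables. It vanishes for a proportion $\ll Q^{-L/4}$ of their values. Fix values for which it does not vanish. Then $P$ divides a given non-zero polynomial of degree $\ll\ell$, which leaves $\ll\ell$ choices. For each choice with $P\nmid F_0$, the congruence $F(z)\equiv0$ determines $z_{00}$ modulo $P$. This leaves a proportion $\ll\ell Q^{-L/4}$ of the box. Summing over $x$ completes the proof.
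\end{proof}

\subsection{Removing the bad places}
Let $\Omega_D(b)\subset\Omega_D$ be the set of elements whose bad places have total degree at least $b$. The sums below run over all $D$ of degree $m$ disjoint from $S$.

\begin{proposition}\label{propsieve}
There is an absolute constant $\varepsilon>0$ such that the following hold whenever $\phi_S$ has complexity $c\le m/2$.
\begin{enumerate}
\item For $0<b\le\varepsilon m/f^2$,
\[
\sum_DI^*(\phi_S\otimes\one_{\Omega_D(b)})\ll Q^{(f+1)m-b/(100f)+O(fc)+o(m)}.
\]
\item We have
\[
\sum_D\Bigl(I(\phi_S\otimes\one_{\Omega_D^\good})-\vol(\Omega_D^\good)\int\phi_S\Bigr)\ll Q^{(f+1)m-\varepsilon m/(100f^3)+O(fc)+o(m)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $m$ is large. Put $H=m/(10f)$. For $B\le D$, put $\phi_{D,B}=\phi_S\otimes\one_{\Omega_B^\bad}\otimes\one_{\Omega_{D-B}}$. By Proposition \ref{propgood},
\begin{equation}\label{eqbadvolume}
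\int\phi_{D,B}\ll Q^{fm-\deg B+O(fc)+o(m)}.
\end{equation}
The function $\phi_S\otimes\one_{\Omega_B^\bad}$ has complexity $c+3\deg B$. So if $\varepsilon$ is small and $\deg B\le\varepsilon m/f^2$, Proposition \ref{propequi} gives
\begin{equation}\label{eqbadequi}
I_H(\phi_{D,B})-\int\phi_{D,B}\ll Q^{fm-m/(20f)+O(fc)+o(m)}.
\end{equation}
There are $\ll Q^{m+o(m)}$ pairs $(D,B)$.

(1) The bad places of an element of $\Omega_D(b)$ include either a divisor $B$ with $b/2\le\deg B\le b$, or a single place of degree greater than $b/2$. In the first case, the bound follows from \eqref{eqbadvolume}, \eqref{eqbadequi} and Proposition \ref{propcusp}.

In the second case, put $H'=b/(100f)$. Proposition \ref{propcusp} bounds the contribution of $k(x)>H'$. For $k(x)\le H'$, dehomogenize the matrices $A_i$. By \eqref{eqdegrees}, their entries have degree at most $\ell=\lceil(m+c+3H')/2\rceil$. Their determinant is $F\Delta$, where $F$ is the monic polynomial defining the finite part of $D$, and $\Delta$ has $\ll Q^{O(fc)}$ possible values. If $b<2$, the bound follows from \eqref{eqdivisor}. Otherwise the bad place is finite, and we apply Proposition \ref{proplarge} with $L=\lceil b/2\rceil$. This suffices, since $3(f+1)H'-b/8\le-H'$.

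(2) By Lemma \ref{lemsurjective} and Proposition \ref{propcusp}, we may replace $I$ by $I_H$. Take $b=\varepsilon m/f^2$, and let $\mu$ be the M\"obius function. Then
\[
\phi_S\otimes\one_{\Omega_D^\good}=\sum_{B\le D}\mu(B)\,\phi_{D,B}.
\]
For the terms with $\deg B<b$ we use \eqref{eqbadequi}. The sum of the other terms is $\ll Q^{o(m)}\phi_S\otimes\one_{\Omega_D(b)}$ pointwise. So their contribution to $I_H$ is bounded by (1), while their integrals are bounded by \eqref{eqbadvolume}.
\end{proof}

\section{The asymptotic formula}\label{secformula}

We will sum local estimates by means of the following observation. Fix $C>0$. Sum over all finite sets $S$ and positive weights $\delta_v\in\frac1d\Z$, for $v\in S$, whose \emph{total weight} $\sum\delta_v\deg v$ equals $a$. Then
\begin{equation}\label{eqsum}
\sum\ \prod_{v\in S}C\delta_v^fQ^{-\deg v}\ll Q^{o(a)}.
\end{equation}
Indeed, the generating series $\prod_v\bigl(1+CQ^{-\deg v}\sum_\delta\delta^fu^{\delta\deg v}\bigr)$ converges for $0<u<1$.

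\begin{proof}[Proof of Theorem \ref{thmmain}]
(1) The subgroups of index $q+1$ in $G$ are all conjugate, and $|\mathrm{Aut}(G)|=f|G|$. So $fN(n)$ is the mass of the set of global surjections $\rho$ of total weight $\nu=n/d$. Note that $Q^{\alpha n}=Q^{(f+1)\nu}$.

Let $S$ be the set of places at which $\rho$ is ramified but not basic. Let $\rho_S$ be the tuple of local classes at $S$, and let $a$ be its total weight. Let $\phi_{\rho_S}$ be the product of the corresponding functions \eqref{eqexact}. If $\gamma$ has size at most $k$, then $U_v(k+1)\gamma$ is bi-invariant under $U_v(2k+1)$. So by Lemma \ref{lemorbital}(1) and \eqref{eqweight}, we may take $\phi_{\rho_S}$ to have complexity at most $20a$. By \eqref{equnfold}, Lemma \ref{lemorbital} and Proposition \ref{propgood},
\begin{equation}\label{eqcompare}
fN(n)=\sum_{S,\rho_S}\sum_DI(\phi_{\rho_S}\otimes\one_{\Omega_D^\good}),\qquad
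z_n=\sum_{S,\rho_S}\sum_D\vol(\Omega_D^\good)\int\phi_{\rho_S},
\end{equation}
where $\deg D=\nu-a$. By Corollary \ref{cormass} and \eqref{eqsum}, the number of pairs $(S,\rho_S)$ of total weight $a$ is
\begin{equation}\label{eqdata}
\ll Q^{(f+1-1/20)a+o(a)}.
\end{equation}

Choose absolute constants $\varepsilon_1,\varepsilon_2>0$, with $\varepsilon_1$ small in terms of $\varepsilon$ and $\varepsilon_2$ small in terms of $\varepsilon_1$. By Proposition \ref{propsieve}(2) and \eqref{eqdata}, the parts of the two sums \eqref{eqcompare} with $a\le\varepsilon_1\nu/f^4$ differ by
\[
\ll Q^{(f+1)\nu-\varepsilon\nu/(200f^3)+O(\varepsilon_1\nu/f^3)+o(\nu)}.
\]
This is a power saving. By \eqref{eqdata}, the rest of the sum for $z_n$ is $\ll Q^{(f+1)\nu-\varepsilon_1\nu/(20f^4)+o(\nu)}$.

It remains to bound the number of surjections with $a>\varepsilon_1\nu/f^4$. Let $a'$ be the total weight of the exceptional places of $\rho$, and let $m$ be the total degree of its simple places. There are $\ll\nu^2$ pairs $(a',m)$, and we fix one. A simple place has weight in $[1-2^{-f/2},1]$. Hence $m\ge\nu-a'$ and
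\begin{equation}\label{eqdeficit}
(f+1)(a'+m)\le(f+1)\nu+4f2^{-f/2}\nu.
\end{equation}

Suppose first that $a'\ge\varepsilon_2\nu/f^6$. Apply Proposition \ref{propcut}, using the functions of Proposition \ref{propmajorant} at the exceptional places and $\one_{\Omega_v}$ at the simple places. Sum over the places and types by \eqref{eqsum}. The number of surjections is
\[
\ll Q^{(f+1)(a'+m)-\varepsilon_2\nu/(20f^6)+o(\nu)}.
\]

Suppose now that $a'<\varepsilon_2\nu/f^6$. Then the simple non-basic places have total degree at least $b=\varepsilon_1\nu/(2f^4)$. Let $S'$ be the set of exceptional places and $D$ the divisor of simple places. By Proposition \ref{propgood}, the class of $\rho$ contributes at least $1$ to $I(\phi_{\rho_{S'}}\otimes\one_{\Omega_D(b)})$. By Proposition \ref{propsieve}(1) and \eqref{eqdata}, the number of surjections is
\[
\ll Q^{(f+1)(a'+m)-\varepsilon_1\nu/(200f^5)+O(\varepsilon_2\nu/f^5)+o(\nu)}.
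\]

In both cases the saving in the exponent is at least an absolute constant times $\nu/f^6$. Since $f\ge r_0$, it exceeds the loss $4f2^{-f/2}\nu$ in \eqref{eqdeficit}. This proves (1).

(2) Put $P(T)=\prod_v\bigl(1-(Q^fT^d)^{\deg v}\bigr)Z_v(T)$. By Lemma \ref{lemmass} and Corollary \ref{cormass}, this product converges absolutely for $|T|^d<Q^{-(f+1)+1/20}$. In particular $P(Q^{-\alpha})>0$. The formula for the zeta function of $K$ gives
\[
\sum_nz_nT^n=\frac{1}{1-Q^{f+1}T^d}\cdot\frac{P(T)}{1-Q^fT^d}.
\]
The second factor, say $\sum_kp_kT^k$, is holomorphic on a disc of radius greater than $Q^{-\alpha}$. Hence (2) follows from (1), with $\Theta(n)=f^{-1}\sum_{k\equiv n\bmod d}p_kQ^{-\alpha k}$. This function has the stated mean value, and it is non-negative because $N(n)$ is.
\end{proof}

Corollary \ref{corfixed} follows by summing over $n$, since there $\gcd(e,f)=e$.

\begin{proof}[Proof of Corollary \ref{corfrob}]
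In \eqref{eqcompare}, adjoin to $S$ the places of $\Sigma$ with the prescribed unramified classes. This increases the complexity by a bounded amount. The discarded terms are among those already discarded. So the mass of the surjections with these classes is, up to a power-saving error, the coefficient of $T^n$ in
\[
\prod_{v\in\Sigma}\frac{|C_v|}{|G|}\cdot\prod_{v\notin\Sigma}Z_v(T).
\]
As above, the coefficients of the last product have partial sums $\asymp Q^{\alpha n}$.
\end{proof}

The size of $r$, as opposed to that of $f$, was used only to pay for the level in \eqref{eqmajorant}. It is natural to expect that this condition is an artefact of the method.

\begin{question}
Does Theorem \ref{thmmain} hold over $\F_2(t)$? Does its analogue hold for $\PGL_2(\F_{p^f})$ over a fixed function field of odd characteristic $p$?
\end{question}

\end{document}
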